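# Rational cubic fourfolds and modular curves of genus zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a very general cubic fourfold in the Hassett divisor $\mathcal C_d$ is irrational unless $d\in\{14,26,38,42,62,78,98\}$. The reason is that rationality forces the modular curve $X_0(d/2)^+$ to have genus zero. We also prove a birational Torelli theorem, which disproves Huybrechts' conjecture that cubic fourfolds with equivalent Kuznetsov components are birational.

## 1. Results

All varieties are smooth, complex and projective. For a fourfold $X$, let $A(X)$ be the lattice of integral Hodge classes in $H^4$, and let $T(X)$ be its orthogonal complement. For a very general cubic $X\in\mathcal C_d$, the lattice $A(X)$ has rank $2$ and discriminant $d$.

Call $d$ *admissible* if it is not divisible by $4$, by $9$, or by an odd prime $p\equiv2\pmod 3$. These are the discriminants with an associated K3 surface [Ha, AT]. Kuznetsov's conjecture [Ku] predicts rationality for all of them.

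The best previous results are the following.

- Cubics in $\mathcal C_{14}$, $\mathcal C_{26}$, $\mathcal C_{38}$ and $\mathcal C_{42}$ are rational [BD, RS].
- The very general cubic is irrational, by the theory of atoms of Katzarkov–Kontsevich–Pantev–Yu [KKPY].
- Using [G1], Fay [Fa] proved irrationality of the very general member of $\mathcal C_d$ when there is no associated twisted K3 surface, and similarly for Gushel–Mukai fourfolds. Guéré [G2] then showed that a rational cubic has an associated untwisted K3 surface; see also [Sin].
- A preprint of OpenAI, described in [G2], uses the Sarkisov program to obtain irrationality for all sufficiently large $d$. I know of no explicit admissible $d$ for which irrationality had been proved.

**Theorem A.** *Let $X$ be a cubic fourfold with $A(X)$ of rank $2$ and discriminant $d$. If $X$ is rational, then*
$$d\in\{14,26,38,42,62,78,98\}.$$

This settles rationality of the very general member of every Hassett divisor except $d=62,78,98$, which I do not decide. In particular, Kuznetsov's conjecture fails on $\mathcal C_{74}$.

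**Theorem B.** *Let $X$ be a cubic fourfold with $A(X)$ of rank $2$ and admissible discriminant outside that list. Then every smooth cubic fourfold birational to $X$ is isomorphic to $X$.*

A very general $X\in\mathcal C_{182}$ has a non-isomorphic Fourier–Mukai partner [P1]. So Huybrechts' conjecture that such partners are birational (see [MS]) is false.

**Theorem C.** *Let $X$ be a Gushel–Mukai fourfold with $A(X)$ of rank $3$ and discriminant $d>8$. If $X$ is rational, then $d\in\{10,20,26,34,50,52,58,82,100\}$.*

The underlying obstruction applies to every cubic fourfold. Let $\Lambda$ be an even unimodular lattice of signature $(4,20)$ with a Hodge structure of K3 type. Assume that its lattice $N$ of Hodge classes has signature $(2,*)$. Put
$$D_\Lambda=\{[\Omega]\in\mathbb P(N_{\mathbb C}):\Omega^2=0,\ \Omega\cdot\bar\Omega>0\}.$$
Let $\mathfrak M(\Lambda)$ be the Baily–Borel compactification of the quotient of $D_\Lambda$ by the Hodge isometries of $\Lambda$. Call two of its points *linked* if they are equal or joined by a chain of rational curves.

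The Mukai lattice $\widetilde H(X)$ of a cubic contains a lattice $A_2$ of Hodge classes whose complement is $H^4_{\rm prim}(X,\mathbb Z)$, up to sign [AT]. The two isotropic lines in $A_2\otimes\mathbb C$ are exchanged by a reflection. They define an interior point $g(X)\in\mathfrak M(\widetilde H(X))$, the *Gepner point*.

**Theorem D.** *Let $X$ be any smooth cubic fourfold such that $g(X)$ is not linked to a boundary point. Then $X$ is irrational. If a smooth cubic $X'$ is birational to $X$, there is a Hodge isometry $\widetilde H(X)\cong\widetilde H(X')$ under which $g(X)$ and $g(X')$ are linked.*

**Method.** We attach to each atom of K3 type a period map from the parameter space of quantum cohomology to $\mathfrak M(\Lambda)$. Its limit at large radius is a cusp for a K3 surface and the Gepner point for a cubic. Up to linking, blow-ups do not change this limit.

To construct the period map we need convergence, an integral structure and a positivity property. We prove that these together are birationally invariant for fourfolds (Theorem 5.2). The main external inputs are Iritani's formal blow-up theorem and Mochizuki's theorem on nilpotent orbits. None of the irrationality results above is used.

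## 2. Positive structures

A *structure* $\mathcal H$ is a TERP structure of weight $0$ [He]. It consists of:

- a holomorphic bundle on the $z$-line, with a connection whose only pole is at $0$ and has order at most $2$;
- a flat, nondegenerate, symmetric pairing $P$ between the fibres at $-z$ and $z$;
- a real form $V_{\mathbb R}$ of the space $V$ of multivalued flat sections, on which $\chi(v,w)=P(v(e^{-\pi i}z),w(z))$ is real.

In a holomorphic frame, the flat sections form a matrix $\Phi(z):V\to\mathbb C^n$ with $z\partial_z\Phi=(U/z+O(1))\Phi$. Conjugation on the unit circle is $x\mapsto c(z)\bar x$, where $c(z)=\Phi(z)\overline{\Phi(1/\bar z)}^{\,-1}$. A *variation* over a complex manifold $M$ is a flat family of structures in which $z\nabla$ has no pole in the directions of $M$.

Call $\mathcal H$ *positive* (that is, pure and polarized) if it has a holomorphic $P$-orthonormal frame on $|z|\le1$ that is real on $|z|=1$. Such a *real orthonormal frame* extends to $\mathbb C$ by reflection. Positivity passes to direct sums, orthogonal summands and tensor products. It is unaffected by the twist $\Phi\mapsto e^{-t/z}\Phi$, since one can multiply the frame by $e^{\bar tz}$.

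Let $\mathcal H^{(s)}$ be the pull-back under $z\mapsto e^{-s}z$. Its positivity depends only on $\operatorname{Re}s$. Call $\mathcal H$ *good* if $\mathcal H^{(s)}$ is positive for all $s\ge0$.

We use two standard facts.

**(F1)** Suppose the matrices $P,c$ of $\mathcal H'$ are close to those of a positive $\mathcal H$ on $\frac12\le|z|\le2$. Then $\mathcal H'$ is positive, with a nearby real orthonormal frame. This is continuity of the Birkhoff factorization.

**(F2)** A positive variation is a harmonic bundle [He]. In real orthonormal frames its connection along $M$ is $d+C/z+A+z\bar C$, with $A$ real and antisymmetric. Suppose $M$ is a disc of radius $r$ and the eigenvalues of $C$ are bounded by $m$. Then Simpson's estimate gives $|C|\le\mathrm{const}(n,r)(1+m)$ at the centre [Sim, Lemma 2.7], [M2, §2].

**Lemma 2.1.** *Let $\mathcal H_k$ be positive variations over a connected open set $M\subset\mathbb C$ with coordinate $b$. Suppose that, in holomorphic frames on $|z|\le 2$, their matrices $z\nabla_{\partial_b}$, $P$, $c$ converge locally uniformly to those of a variation $\mathcal H$. If $\mathcal H$ is positive at one point, it is positive everywhere.*

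*Proof.* Take a path from that point to any other. Let $G_k$ be the matrix of a real orthonormal frame that is $A$-parallel along the path. By (F1), we may assume that the $G_k$ converge at the initial point.

The eigenvalues of $C_k$ are those of $z\nabla_{\partial_b}$ at $z=0$. By (F2), the $C_k$ are therefore uniformly bounded along the path. Gronwall's inequality bounds $G_k^{\pm1}$ on $|z|=3/2$, and hence inside that circle. A subsequential limit at the endpoint is a real orthonormal frame. ∎

**Lemma 2.2.** *A positive variation over a connected manifold that is good on a nonempty open set is good everywhere.*

*Proof.* Let $R(m)\in(0,\infty]$ be the supremum of those $a$ for which $\mathcal H(m)^{(s)}$ is positive for all $s\in[0,a]$. By (F1), $R$ is lower semicontinuous.

Let $f$ be a closed holomorphic disc in $M$. Let $h$ be a polynomial with $0<\operatorname{Re}h<R\circ f$ on the boundary circle. For $\lambda\in[0,1]$, the variation $\zeta\mapsto\mathcal H(f(\zeta))^{(\lambda h(\zeta))}$ is positive near that circle. The set of $\lambda$ for which it is positive on the whole disc contains $0$. It is open by (F1) and closed by Lemma 2.1. Hence $R(f(0))\ge\operatorname{Re}h(0)$.

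If the boundary of $f$ meets the interior of $\{R=\infty\}$, we can make $\operatorname{Re}h(0)$ arbitrarily large. Every point near the closure of that interior is the centre of such a disc. So the interior is closed, and equals $M$. ∎

### Gluing

Fix a small $\epsilon>0$. Put $S_+=\{-\epsilon<\arg z<\pi+\epsilon\}$, $S_-=e^{-\pi i}S_+$, and
$$\mathcal T(a)=\{t\in\mathbb C^k:\operatorname{Re}(t_{i+1}-t_i)>a,\ |\arg(t_{i+1}-t_i)|<\tfrac\pi2-2\epsilon\}.$$
Take structures $\mathcal H^1,\dots,\mathcal H^k$ and a real automorphism $\Sigma$ of $\bigoplus V^i$ with $(\Sigma-1)V^i\subset\bigoplus_{j>i}V^j$. Put $\Phi^0=\bigoplus e^{-t_i/z}\Phi^i$. On the right component of $S_+\cap S_-$ let $J=\Phi^0\Sigma(\Phi^0)^{-1}$. On the left component let $J(z)$ be the $P$-adjoint of $J(-z)$. For $t\in\mathcal T(a)$ with $a$ large, $J-1$ is exponentially small at $0$.

The *gluing* $\mathcal G(t)$ is the structure that admits flat isomorphisms $\Xi_\pm$ from the twisted direct sum over $S_\pm$ with the following properties. They and their inverses are bounded near $0$, they preserve real structures, and
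$$\Xi_+=\Xi_-J,\qquad P(\Xi_-\,\cdot,\Xi_+\,\cdot)=P.$$
It is unique by the removable singularity theorem, and is unchanged if $\epsilon$ shrinks. It exists by the Malgrange–Sibuya theorem, which we use in this form:

**(F3)** An exponentially small jump $J$, holomorphic in parameters, equals $\Xi_-^{-1}\Xi_+$, where the $\Xi_\pm$ are holomorphic in the parameters and have a common invertible asymptotic expansion. If $|J-1|\le\delta e^{-1/|z|}$ for $|z|\le3$ with $\delta$ small, one can take $\Xi_\pm=1+O(\delta)$ for $|z|\le2$, on slightly narrower sectors.

For the estimate, cut off $J-1$ in the angle and solve the resulting $\bar\partial$-equation by a Neumann series.

Call positive variations $\mathcal H^i$, together with $\Sigma$, *$B$-bounded* if the following hold for some Euclidean norms on the $V^i$. The norm of $\Sigma$ and the eigenvalues of $U$ are bounded by $B$. In real orthonormal frames, $|\Phi^i(z)^{\pm1}|\le e^{B/|z|}$ for $|z|\le3$ and $|\arg z|\le2\pi$. Locally on $M$ this always holds for some $B$.

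**Lemma 2.3.** *There is a constant $a$, depending only on $B$, $\epsilon$ and the rank, such that the gluing of $B$-bounded positive variations is positive on $M\times\mathcal T(a)$. It is good there if and only if all the $\mathcal H^i$ are good.*

*Proof.* The first assertion follows the method of [HS, §9]. In real orthonormal frames of the twisted summands, the $(j,i)$ block of $J-1$ on the right sector is
$$e^{-(t_j-t_i)/z-(\bar t_j-\bar t_i)z}\,\Phi^j\Sigma_{ji}(\Phi^i)^{-1}.$$
Its norm is at most $Be^{(2B-a\sin\epsilon)/|z|}$. For large $a$, (F3) and (F1) give positivity.

Suppose the $\mathcal H^i$ are good. By (F1), $(\mathcal H^i)^{(s)}$ is positive for $\operatorname{Re}s>-r$, with $r>0$ depending only on $B$ and the rank. So (F2) gives $|C(\partial_s)|=O(e^s)$ for $s\ge0$.

Let $g_s(z)$ be an $A$-parallel real orthonormal frame, written in flat coordinates. By Gronwall's inequality, $|g_s^{\pm1}|\le\exp O(e^s)$ on $|z|=3$. The holomorphic matrix $G_s=\Phi^i(e^{-s}z)g_s$ and its inverse satisfy the same bound on that circle, hence inside it. So the fundamental matrix $g_s^{-1}=G_s^{-1}\Phi^i(e^{-s}z)$ and its inverse are bounded by $\exp(B'e^s/|z|)$, with $B'$ depending only on $B$ and the rank.

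Now $\mathcal G(t)^{(s)}$ is the gluing of the $(\mathcal H^i)^{(s)}$ with parameter $e^st$. Thus the first estimate applies uniformly in $s\ge0$, once $a$ is large.

Conversely, suppose the gluing is good. Fix a point of $M$, a parameter $t\in\mathcal T(a)$, and a thin rectangle $0<\operatorname{Re}s<s_0$, $|\operatorname{Im}s|<\epsilon'$. The gluing of the $(\mathcal H^i)^{(s)}$ with parameter $\lambda t$ is $\mathcal G(e^{-s}\lambda t)^{(s)}$. For large $\lambda$ it is therefore positive on the rectangle.

Multiply the holomorphic frame of the $i$-th summand by $e^{\lambda\bar t_iz}$. By (F3), the matrices $z\nabla_{\partial_s},P,c$ of this gluing tend to those of $\bigoplus(\mathcal H^i)^{(s)}$ as $\lambda\to\infty$. That sum is positive for small $s$. By Lemma 2.1 it is positive on the rectangle. ∎

## 3. Quantum cohomology

Let $\dim Y=n$, and let $\mathsf H(Y)$ be the complex span of the rational Hodge classes. We consider the quantum product $\star_\tau$ on $H^{\rm ev}(Y)$ for $\tau\in\mathsf H(Y)$. Write $\tau=\tau_0+\tau_2+\tau'$ for its components of degree $0$, $2$ and at least $4$.

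Call $Y$ *convergent* if its genus-zero invariants satisfy
$$|\langle\gamma_1,\dots,\gamma_m\rangle_\beta|\le m!\,C^{m+\omega\cdot\beta}.$$
Here $\omega$ is ample, the $\gamma_i$ lie in a fixed basis adapted to $\mathsf H(Y)$, and at most two lie outside $\mathsf H(Y)$.

The coefficient of the Novikov monomial $Q^\beta$ in the product is polynomial in $\tau'$, of degree $O(1+\omega\cdot\beta)$. So $Y$ is convergent if and only if the product converges near $(Q,\tau)=(0,\tau_*)$ for one, or equivalently every, $\tau_*$. In that case we set $Q=1$, and let $\mathcal D_Y\subset\mathsf H(Y)$ be the open domain of absolute convergence. It is connected.

The quantum connection is
$$\nabla_a=\partial_a+z^{-1}a\star_\tau,\qquad \nabla_{z\partial_z}=z\partial_z-U/z+\mu.$$
Here $\mu=(\deg-n)/2$, and $U$ is quantum multiplication by the Euler field.

Let $K(Y)$ be topological $K^0$ modulo torsion. Its Euler form is unimodular. Following [I1, GGI], identify $K(Y)\otimes\mathbb C$ with the flat sections by
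$$\Phi_Y(E)=(2\pi)^{-n/2}L(\tau,z)\,z^{-\mu}z^{c_1}\,\widehat\Gamma_Y\operatorname{Ch}E,\qquad \operatorname{Ch}=(2\pi i)^{\deg/2}\operatorname{ch}.$$
Here $L$ is the standard fundamental solution. It equals $e^{-\tau/z}$ at $Q=0$ and converges where the product does.

With $P$ the Poincaré pairing, $\chi$ is the Euler form. Translation of $\tau$ by $2\pi i\,\mathrm{NS}(Y)$ corresponds to tensoring by line bundles. Everything is equivariant for the Hodge group.

The subbundle with fibre $\mathsf H(Y)$, with the real form given by $K(Y)$, is a variation $\mathcal H_Y$ over $\mathcal D_Y$. The rescaling $\mathcal H\mapsto\mathcal H^{(s)}$ is the *Euler flow*. It adds $sc_1$ to $\tau$ and multiplies the component of degree $2j$ by $e^{(1-j)s}$.

The next lemma is essentially [I2, Theorem 3.9]. We also need its proof.

**Lemma 3.1.** *Let $Y$ be convergent. Let $\tau$ range over a compact subset of $\mathsf H(Y)$, and $\omega$ over a compact set of ample classes. Then $\mathcal H_Y(\tau-y\omega)$ is positive for all large $y$.*

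*Proof.* Identify $V$ with cohomology by $\operatorname{ch}$, so that $y^\mu$ is a real operator. The quantum corrections are exponentially small in $y$. Conjugation by $y^\mu$ divides an operator of degree $2k$ by $y^k$. Hence, locally uniformly in $z\ne0$,
$$y^{-\mu}\,\Phi_Y(\tau-y\omega)\,y^{\mu}\longrightarrow(2\pi)^{-n/2}e^{-\tau_0/z}e^{\omega/z}z^{-\mu}(2\pi i)^{\deg/2}.\tag{1}$$
By (F1), it suffices to show that the limit is positive. We may take $\tau_0=0$.

For $\mathbb P^1$ with $\int\omega=1$, the sections $1$ and $z+2\omega$ are conjugate and isotropic, and they pair to $2$. So the real and imaginary parts of $1$ form a real orthonormal frame. Symmetric powers give the case of $\mathbb P^m$.

In general, use the Lefschetz decomposition. For a primitive real Hodge class $a$ of degree $2k$, the map $\omega^j\mapsto i^ka\omega^j$ identifies the limit structure of $\mathbb P^{n-2k}$ with the summand generated by $a$. By the Hodge–Riemann relations, it preserves the pairing up to a positive constant. ∎

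Let $\mathcal N_Y$ be the component of the positive locus that contains these points.

### Atoms

Let $\mathcal D_Y^\circ$ be the locus where $U$ has the maximal number of distinct eigenvalues $u_i$. Its complement is analytic. On $\mathcal D_Y^\circ$, the connection on all of $H^{\rm ev}(Y)$ splits formally at $z=0$ as
$$\bigoplus_i e^{-u_i/z}\otimes R_i,$$
with each $R_i$ free over $\mathbb C[[z]]$. The condition that every $R_i$ be regular singular is closed and analytic in $\tau$.

Suppose it holds. For generic $\theta$, the splitting lifts uniquely to the sector $\theta\le\arg z\le\theta+\pi$. This gives a $\chi$-semiorthogonal decomposition $K(Y)\otimes\mathbb C=\bigoplus V_i$, where $V_i$ is identified with the flat sections of $R_i$. The decomposition is locally constant in $(\tau,\theta)$, and changes by mutations across Stokes directions [HS, §8], [SaSh, §§2–3].

Call $Y$ *integral* if the $R_i$ are regular singular and $K(Y)=\bigoplus\Lambda_i$, where $\Lambda_i=K(Y)\cap V_i$. Each $\Lambda_i$ is then unimodular. So mutations preserve this condition, and they preserve $\Lambda_i$ as a lattice of flat sections of $R_i$. It therefore suffices to check integrality on a nonempty open set.

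An *atom* is a pair $(R_i,\Lambda_i)$, with its pairing and Hodge structure. Call $Y$ *tame* if it is convergent and integral, and $\mathcal H_Y$ is good on $\mathcal N_Y$.

## 4. Blow-ups in codimension two

Let $\varphi:\widetilde Y\to Y$ be the blow-up of a connected subvariety $\iota:Z\hookrightarrow Y$ of codimension $2$. Let $j:D\hookrightarrow\widetilde Y$ be the exceptional divisor, and let $\pi:D\to Z$ have fibre $\ell$. Let $\delta_1,\delta_2$ be the Chern roots of the normal bundle $\nu$, and put $\rho=\delta_1+\delta_2$.

Write $(\alpha,\gamma)$ for the class $\varphi^*\alpha+j_*\pi^*\gamma$. Use the Novikov monomials $Q^{\varphi_*\beta}q^{-D\cdot\beta}$ on $\widetilde Y$ and $Q^{\iota_*\beta}q^{-\rho\cdot\beta}$ on $Z$.

In a nonzero invariant of $\widetilde Y$, the dimension axiom determines $D\cdot\beta$ from $\varphi_*\beta$ and the insertions. It also gives $|D\cdot\beta|=O(1+k+\omega\cdot\varphi_*\beta)$, where $k$ is the number of insertions of degree at least $4$. Hence $\widetilde Y$ is convergent if and only if its product converges near $Q=\tilde\tau=0$ for one, or equivalently every, $q\neq0$.

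**Lemma 4.1.** *Let $\widetilde Y$ be convergent. Let $\omega$ range over a simplex whose vertices are ample classes or pull-backs of ample classes. Let $\tau$ range over a small neighbourhood of a compact subset of $H^2\cap\mathsf H(\widetilde Y)$. Then $\tau-y\omega\in\mathcal N_{\widetilde Y}$ for all large $y$.*

*Proof.* We may include an ample vertex, so it suffices to prove positivity. There is an ample class $\omega_0$ on $Y$ with $\omega-\varphi^*\omega_0$ nef throughout the simplex. So the classes with $\varphi_*\beta\ne0$ contribute exponentially small terms.

By compactness, we may argue along a sequence on which $\tau$ and $\omega$ converge. If the limit of $\omega$ is ample, Lemma 3.1 applies. Otherwise the limit is the pull-back of an ample class.

The multiples of $\ell$ contribute correspondences supported on $\widetilde Y\times_Y\widetilde Y$. This space has two components, both of dimension $n$. So these contributions do not lower degree, and their degree-preserving parts are scalars on each of the summands $H(Y)$ and $H(Z)$. By the differential equation, the degree-preserving part of $L$ has the form $e^{-u/z}$ on each summand, with $u$ bounded.

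Any limit in (1) is therefore a direct sum of twists of the limits for $Y$ and $Z$. On the summand $H(Z)$, the minus sign in the pairing is compensated by the extra factor $i$ in the real structure. The limit is positive. ∎

We use the codimension-two case of [I3, Theorem 5.18], with the Hodge equivariance proved in [I4].

**Iritani's theorem.** *There is an invertible formal change of variables $\tilde\tau\mapsto(\tau,\varsigma)$ from $\mathsf H(\widetilde Y)$ to $\mathsf H(Y)\oplus\mathsf H(Z)$, defined over $\mathbb C[q^{\pm1}][[Q,\tilde\tau]]$. There is an isomorphism $\Psi$, over $\mathbb C[z]((q^{-1}))[[Q,\tilde\tau]]$, from the quantum connection of $\widetilde Y$ to the pull-back of the direct sum of those of $Y$ and $Z$. These maps are homogeneous and Hodge-equivariant, and $\Psi$ preserves the pairings. Their values at $Q=\tilde\tau=0$ satisfy*
$$\tau^\circ=O(q^{-1}),\qquad\varsigma^\circ=-q+\pi i\rho+O(q^{-1}),\qquad\Psi^\circ=\operatorname{diag}(1,i)+O(q^{-1}).$$

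We now prove an analytic and integral version, of the kind proposed in [I5, §3]. The asymptotics in Step 1 are closely related to those of [ShSh].

**Proposition 4.2.** *Suppose $Z$ is convergent. Then $\widetilde Y$ is convergent if and only if $Y$ is.*

*In that case, fix $t>0$ and put $\log q=\log t+\pi i$. For small $Q=e^\eta$ and $\tilde\tau$, the change of variables converges. The quantum connection of $\widetilde Y$ at $\tilde\tau+\varphi^*\eta-D\log q$ is the gluing, with $(t_1,t_2)=(0,t)$, of those of*
$$Y\text{ at }\tau+\eta\qquad\text{and}\qquad Z\text{ at }\varsigma-t+\iota^*\eta-\rho\log q.$$
*Here $\Sigma(E,F)=(E,F-\iota^*E)$, and $\Xi_+$ induces Orlov's isomorphism*
$$\Theta:K(Y)\oplus K(Z)\xrightarrow{\ \sim\ }K(\widetilde Y),\qquad\Theta(E,F)=\varphi^*E-j_*\pi^*F.$$

*Proof.* Put $p=(Q,\tilde\tau)$. Let $\widetilde\Phi$ be the fundamental matrix of $\widetilde Y$, and $\Phi^0$ that of the twisted direct sum. Formally,
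$$\widetilde\Phi=\widetilde L(p)\,\widetilde\Phi_0\,e_\eta,\qquad\Phi^0=L^0(p)\,\Phi^0_0\,e_\eta.$$
Here $e_\eta$ multiplies $\operatorname{Ch}$ by $e^{-\eta}$. The matrices $\widetilde L$ and $L^0$ lie in $1+z^{-1}\mathrm{Mat}[z^{-1}][[p]]$ and equal $1$ at $p=0$. Flatness of $\Psi$ gives
$$\Psi\,\widetilde L=L^0\,\Psi^\circ.\tag{2}$$

**Step 1: the fibre $p=0$.** The exponential factors are $1$ and $e^{-t/z}$. So $(\Psi^\circ)^{-1}$ has unique flat lifts $\Xi_\pm$ on $S_\pm$. By uniqueness they are compatible with the pairings. Define $\Theta$ by $\widetilde\Phi_0\Theta=\Xi_+\Phi^0_0$.

To compute $\Theta$, homogeneity lets us put $z=1$ and let $q\to\infty$ with $-\epsilon<\arg q<\pi+\epsilon$. For dimension reasons, only $\beta=0$ and $\beta=\ell$ contribute to $D\star$. The flatness equation becomes
$$q\partial_q\alpha=-\iota_*\gamma,\qquad q\partial_q\gamma=\iota^*\alpha+(\rho+q)\gamma.\tag{3}$$
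Put
$$I[f](b)=\frac1{2\pi i}\int_{\operatorname{Re}s=1/2}\Big(\iota_*\frac{f(s)b}{s},\ f(s)b\Big)\,ds,$$
$$f_1=\Gamma(s+\delta_1)\Gamma(s+\delta_2)\Gamma(1-s)\,q^{-s},\qquad f_2=\frac{\Gamma(s+\delta_1)\Gamma(s+\delta_2)}{\Gamma(s)}\,t^{-s}.$$
The integrals converge for $|\arg q|<3\pi/2$ and $|\arg t|<\pi/2$ respectively. Put
$$a=(2\pi)^{-n/2}\widehat\Gamma_Y\operatorname{Ch}E,\qquad b=(2\pi)^{-(n-2)/2}\widehat\Gamma_Z\operatorname{Ch}F.$$
We claim that
$$\widetilde\Phi_0(\varphi^*E)=(a,0)-I[f_1](\iota^*a/\widehat\Gamma_\nu),\qquad\widetilde\Phi_0(j_*\pi^*F)=I[f_2](ib).\tag{4}$$

Both right sides solve (3). To see this, shift $s$ by $1$ and use $\iota^*\iota_*=\delta_1\delta_2$. The pole of $f_1$ at $s=1$ accounts for the term $\iota^*a$.

It remains to compare the two sides as $q\to0$. Put
$$e(u)=(u-\delta_1)(u-\delta_2),\qquad G(u)=q^u\,\Gamma(1+u)\Gamma(1+\delta_1-u)\Gamma(1+\delta_2-u)/\widehat\Gamma_\nu.$$
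The blow-up formulas for cohomology and Chern classes, together with Grothendieck–Riemann–Roch, give
$$j_*h(D)=\Big(-\iota_*\operatorname{Res}\frac{h(u)}{e(u)},\ \operatorname{Res}\frac{u\,h(u)}{e(u)}\Big),$$
$$q^D\widehat\Gamma_{\widetilde Y}=\varphi^*\widehat\Gamma_Y\Big(1+j_*\frac{G(D)-1}{D}\Big),\qquad\operatorname{Ch}(j_*\pi^*F)=j_*\Big(\frac{1-e^{-2\pi iD}}{D}\operatorname{Ch}F\Big).$$
Here $h$ is any power series over $H^*(Z)$, and $\operatorname{Res}$ sums the residues near $u=0$. On the other hand,
$$f_1(-u)=\widehat\Gamma_\nu\frac{G(u)}{e(u)},\qquad f_2(-u)=-\widehat\Gamma_\nu\frac{G(u)}{e(u)}\cdot\frac{1-e^{-2\pi iu}}{2\pi i}.$$
Move the contours to $\operatorname{Re}s=-1/2$. The residues give $(2\pi)^{-n/2}q^D\widehat\Gamma_{\widetilde Y}\operatorname{Ch}$ of $\varphi^*E$ and of $j_*\pi^*F$ respectively. The remainders are $O(|q|^{1/2})$. This proves (4).

Now let $q\to\infty$. The first solution in (4) tends to $(a,0)$ throughout the sector, so $\Theta(E,0)=\varphi^*E$. By the asymptotics of the Whittaker function, the second is $e^{-t}\big(0,\,it^\rho b\big)+o(e^{-t})$ for $t>0$. We also have $\Psi^\circ\to\operatorname{diag}(1,i)$ and
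$$\varsigma^\circ-\rho\log q=t-\rho\log t+O(1/t).$$
Hence $\Theta(0,F)=-j_*\pi^*F$.

Finally, compatibility with the pairings gives $\chi(\Theta v,\Theta w)=(\chi_Y\oplus\chi_Z)(\Sigma v,w)$. This yields the stated $\Sigma$. Both $\Theta$ and $\Sigma$ commute with $e_\eta$.

**Step 2: deformation.** Suppose $Y$ is convergent. Use $(Q,\tau-\tau^\circ,\varsigma-\varsigma^\circ)$ as the coordinates $p$. Then $L^0$ converges.

We first bound its growth. The Taylor term of degree $k$ of $(L^0)^{\pm1}$ has degree $O(k)$ in $1/z$, because the differential equation along the rays $\lambda p$ has nilpotent residue. The equation in $z$ gives a bound $\mathrm{const}\cdot e^{R/|z|}$ for $|p|\le r$. Apply Cauchy's inequalities in $p$ and in $1/z$. For $|p|\le r/2$, the coefficient of $z^{-m}$ is then at most $\mathrm{const}\cdot(eR|p/r|^\kappa/m)^m$, for some $\kappa>0$. So the exponential type of $(L^0)^{\pm1}$ in $1/z$ tends to $0$ with $p$.

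Consequently $J(p)=L^0\,\Xi_-^{-1}\Xi_+\,(L^0)^{-1}$ is exponentially close to $1$ for small $p$. By (F3), write $J(p)=\Xi_-(p)^{-1}\Xi_+(p)$, normalized so that $\Xi_\pm(0)=\Xi_\pm$. Then
$$W(p)=\Xi_\pm(p)\,L^0(p)\,\Xi_\pm^{-1}$$
is single-valued on a punctured disc, is holomorphic in $p$, and satisfies $W(0)=1$. Absorb its positive Birkhoff factor into $\Xi_\pm(p)$, so that $W=1+O(1/z)$.

Take Taylor expansions in $p$ and asymptotic expansions in $z$. By (2), $W=\widehat\Xi(p)\,\Psi\,\widetilde L$. Thus $W\widetilde L^{-1}$ has no negative powers of $z$, and is also $1+O(1/z)$. So $W=\widetilde L$, and $\widetilde L$ converges.

The identity $\widetilde L\,1=1-\tilde\tau/z+O(z^{-2})$ shows that the change of variables converges too. Hence $\widetilde Y$ is convergent. Moreover $\widetilde\Phi\,\Theta=\Xi_+(p)\Phi^0$, and $\widetilde L$ and $L^0$ preserve the pairings. This is the asserted gluing.

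If instead $\widetilde Y$ is convergent, use the coordinates $(Q,\tilde\tau)$. Apply the same argument with $\widetilde L$ and $L^0$ exchanged, and with $\Xi_\pm$ and $\Psi$ inverted. ∎

## 5. Birational invariance of tameness

**Proposition 5.1.** *In the setting of §4, suppose $Z$ is tame. Then $\widetilde Y$ is tame if and only if $Y$ is. At generic points matched by Proposition 4.2, the atoms of $\widetilde Y$ are those of $Y$ together with those of $Z$.*

*Proof.* Convergence is covered by Proposition 4.2. The asymptotic expansion of $\Xi_+(p)$ identifies the formal decompositions. For small generic $\theta$, the integral isomorphism $\Theta$ identifies the decompositions $\bigoplus V_i$. This proves the assertions on integrality and atoms.

For goodness, fix an ample class $\omega$ on $Y$ and take $\eta=-y\omega$. Rescale the structures of $Y$ and $Z$ as in (1). Their limits as $y\to\infty$ do not depend on $t$, and the rescaled operators $U$ tend to small scalars. The rescaled $\Sigma$ tends to $1$, because $\iota^*$ raises $\mu$ by $1$. So there is a constant $B$, independent of $t$, with the following property: for each $t$ and all large $y$, the data being glued are $B$-bounded near $\tilde\tau=0$.

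Choose $t$ larger than the constant $a$ of Lemma 2.3, and then take $y$ large. By Lemmas 3.1 and 4.1, the three matched points lie in $\mathcal N_{\widetilde Y}$, $\mathcal N_Y$ and $\mathcal N_Z$. The change of variables is locally biholomorphic, and small changes of $t_1,t_2$ are absorbed by $\tau_0,\varsigma_0$.

By Lemma 2.2, $\mathcal H_{\widetilde Y}$ is therefore good if and only if the glued variation is good. By Lemmas 2.3 and 2.2, this holds if and only if $\mathcal H_Y$ is good. ∎

**Theorem 5.2.** *Every surface and every projective space is tame. A fourfold birational to a tame fourfold is tame.*

*Proof.* By Lemma 2.2, it suffices in each case to check goodness on a nonempty open subset of $\mathcal N_Y$.

*Dimension at most $2$, with $K_Y$ nef.* The quantum product is classical. There is one atom, and it is regular singular. Goodness is clear for a point, and follows from Lemma 3.1 for a curve.

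For a surface, positivity depends only on the quadratic space $\mathrm{NS}_{\mathbb R}$, the vectors $K_Y$ and $\omega=-\operatorname{Re}\tau_2$, and the numbers $c_2$ and $\tau'$. The Euler flow shrinks $\tau'$ and replaces $\omega$ by $\omega_s=\omega+sK_Y$. The function $y_s=\sqrt{\omega_s^2}$ is nondecreasing, and it is concave by the Hodge index theorem. So its derivative $K_Y\cdot\omega_s/y_s$ is bounded.

Since $K_Y^2\ge0$, the pairs $(\omega_s/y_s,K_Y)$ lie in a compact set up to isometry. Thus (1) holds uniformly in $s\geq0$. This gives goodness far out along any compact family of ample rays.

*Projective space.* Convergence is known [I6], and integrality is Gamma conjecture II for $\mathbb P^m$ [GGI, §5]. The mirror theorem identifies the structures on $H^2$, including their real forms, with those of the mirror Laurent polynomials [I1, §4]. These are pure by [Sa]. The signature of the Hermitian form is then constant on $H^2$, so $H^2\subset\mathcal N_Y$ by Lemma 3.1.

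Choose a point of $H^2$ far along the Euler flow, where the $u_i$ have distinct real parts. Nearby structures are gluings of structures of rank one, with $t_i=u_i$ and with $\Sigma$ determined by an exceptional collection. They are good by Lemma 2.3.

*$C\times\mathbb P^1$ with $g(C)\ge1$.* Let $f$ and $h$ be the point classes of the two factors. Write $\tau=\tau_0+xf+(\log q)h+wfh$. Only the fibre class contributes. So the product is the small quantum product of $\mathbb P^1$ over $\mathbb C[f]/f^2$, with Novikov variable $qe^{wf}$.

For $w=0$ and $\operatorname{Re}x\ll0$, the structure is a tensor product of positive structures. These points therefore lie in $\mathcal N_Y$ for all $q$.

Substitute $qe^{wf}$ in the sectorial solutions for $\mathbb P^1$. This exhibits the structure as a gluing of two copies of that of $C$, at $\tau_0+(x\mp\sqrt q\,w)f$. The parameter is $t=(-2\sqrt q,2\sqrt q)$, and the identification of $K$-groups is integral. This gives integrality. Lemma 2.3 gives goodness for $q\gg0$ and $w$ sufficiently small.

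*All surfaces.* Every surface is birational to one already treated. Apply Proposition 5.1 to blow-ups of points.

*Fourfolds.* By weak factorization [AKMW] and Proposition 5.1, it suffices to factor each blow-up into blow-ups and blow-downs with surface centres.

Let $Z$ be a point or a smooth curve in a fourfold $Y$. By Bertini's theorem, it lies on a smooth surface $S\subset Y$. Blowing up the product of the two ideals gives
$$\mathrm{Bl}_{\widetilde S}\mathrm{Bl}_ZY\cong\mathrm{Bl}_{Z'}\mathrm{Bl}_SY.$$
Here $\widetilde S$ is the strict transform, and $Z'$ is the $\mathbb P^1$-bundle over $Z$ in $\mathrm{Bl}_SY$. If $Z$ is a curve, the other three centres are surfaces. If $Z$ is a point, this reduces the problem to the case of a curve. ∎

## 6. Periods of atoms

In this section $Y$ is a surface, or a tame fourfold with $h^{2,0}=0$. The transcendental part of $H^{\rm ev}(Y)$ then lies in the middle degree. There $\mu=0$, and $\Phi_Y$ is a constant multiple of $e^{-U/z}\operatorname{ch}$.

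So the transcendental part of $V_i$ is the corresponding generalized eigenspace of $U$. It is independent of $\theta$, hence constant in $\tau$. In particular, **an atom with nonzero transcendental part is never exchanged with another atom** by continuation in $\mathcal D_Y^\circ/2\pi i\,\mathrm{NS}(Y)$.

Let $(R,\Lambda)$ be an atom such that $(\Lambda,-\chi)$ is a Hodge lattice of the type considered in §1. Since $\chi$ is symmetric, the monodromy in $z$ is trivial. Thus $R$ is a self-dual $\mathbb C[[z]]$-lattice in $\Lambda_{\mathbb C}((z))$.

Call it a *K3 atom* if, on some nonempty open subset of $\mathcal N_Y\cap\mathcal D_Y^\circ$,
$$R+\Lambda_{\mathbb C}[[z]]=\mathbb C\,z^{-1}\Omega+\Lambda_{\mathbb C}[[z]]\qquad\text{with }[\Omega]\in D_\Lambda.\tag{5}$$

For a K3 surface, the formula for $\Phi_Y$ gives a K3 atom whose lattice is the Mukai lattice. Its period is $\Omega=\exp(\tau_2/2\pi i)$. Along $\tau=-y\omega$, this period tends to a cusp of $\mathfrak M(\Lambda)$.

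**Lemma 6.1.** *For a K3 atom, (5) holds on all of $\mathcal N_Y$ outside a proper analytic subset.*

*Proof.* The following conditions are closed and analytic: $R\subset z^{-1}\Lambda_{\mathbb C}[[z]]$, and the polar part of $R$ lies in $N_{\mathbb C}$ and has dimension at most one. So they hold throughout $\mathcal D_Y^\circ$. Off a proper analytic subset, the polar part is a line $\mathbb C\Omega$. It is isotropic because $R$ is self-dual.

Mochizuki's theorem [M1, Theorem 8.14 and its corollary], conjectured in [HS], states the following. If a structure needs no ramification at $z=0$, and $\mathcal H^{(s)}$ is positive for $s\gg0$, then each of its regular singular pieces induces a polarized mixed Hodge structure.

This applies at every point of $\mathcal N_Y\cap\mathcal D_Y^\circ$, because $Y$ is tame. Our piece has trivial monodromy. So it induces a pure polarized Hodge structure of weight $0$ on $N$, with $F^1=\mathbb C\Omega$ and $F^2=0$. Hence $\Omega\cdot\bar\Omega\ne0$, and the sign is constant by connectedness. ∎

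We obtain a locally liftable holomorphic *period map* $\wp$ from this locus to $\mathfrak M(\Lambda)$. The components of $D_\Lambda$ are bounded domains, so $\wp$ extends holomorphically to all of $\mathcal N_Y\cap\mathcal D_Y^\circ$. It is invariant under $2\pi i\,\mathrm{NS}(Y)$, under translation of $\tau_0$, and under the Euler flow.

A *chart* is a basis $\omega_1,\dots,\omega_r$ of $\mathrm{NS}(Y)_{\mathbb Q}$ consisting of integral ample classes. Its coordinates $(x,\tau')$ are given by $\tau=\sum\omega_i\log x_i+\tau'$. If $Y$ is a blow-up as in §4, we also allow some of the $\omega_i$ to be pull-backs of ample classes.

**Lemma 6.2.** *The limit values of $\wp$ at the origins of all charts lie in a single class of linked points. This class also contains every limit value of $\wp(\tau_k-y_k\omega)$, as $y_k\to\infty$, in each of the following cases:*

1. *$\omega$ is ample and the sequence $\tau_k$ is bounded.*
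2. *$Y$ is a blow-up as in §4, $\omega$ is the pull-back of an ample class, and $\tau_k$ converges to a class in $H^2$.*

We call it the *limit class* of the atom.

*Proof.* By Lemmas 3.1 and 4.1, $\wp$ is defined on a polydisc around the origin of each chart, outside an analytic hypersurface. It extends meromorphically to the polydisc. Indeed, Borel's extension theorem [Bo] applies after passing to a finite cover with torsion-free monodromy and resolving singularities.

Resolve this meromorphic map by blow-ups with smooth centres. The fibre over the origin is rationally chain connected. So all limit values at the origin are linked.

Suppose the open cones of two charts meet. Then some sequence tends to both origins, and by compactness of $\mathfrak M(\Lambda)$ the two charts share a limit value. Since the ample cone is connected, the first assertion follows.

In case 1, choose a chart with $\omega$ in the interior of its cone. For fixed $s$ and large $k$, the Euler flow for time $s$ does not change the value of $\wp$. The flowed sequence has $x\to0$ and $\tau'=O(e^{-s})$. Let $s\to\infty$ and take a diagonal sequence.

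In case 2, choose a chart in which $\omega_r$ is ample and the other $\omega_i$ are pull-backs, with $\omega$ a positive combination of all the latter. The coefficient of $\omega_r$ in $c_1(Y)$ is $c=1/(\omega_r\cdot\ell)>0$. Apply the Euler flow for time $-s$. The flowed sequence has $x_1,\dots,x_{r-1},\tau'\to0$ and $x_r=O(e^{-cs})$. Again take a diagonal sequence. ∎

**Proposition 6.3.** *The correspondence of atoms in Proposition 5.1 preserves, in both directions, the Hodge lattice, the property of being a K3 atom, and the limit class.*

*Proof.* Corresponding atoms are isomorphic over open subsets of the domains $\mathcal N$. This gives the first two assertions and identifies the periods there.

In Proposition 4.2, take $\eta=-y_k\omega$ and generic $\tilde\tau_k\to0$. The sequence for $\widetilde Y$ is of type 2 in Lemma 6.2. The sequences for $Y$ and $Z$ are of type 1. Corresponding atoms have equal periods along them, so their limit classes agree. ∎

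**Following an atom.** Let $X$ be a tame fourfold with $h^{2,0}=0$. Factor a birational map $X\dashrightarrow X'$ into blow-ups and blow-downs with surface centres. An atom of $X$ with nonzero transcendental part can be followed through the factorization. Either it reaches $X'$, or at some blow-down it becomes an atom of the centre. In the second case the centre has $p_g>0$, and the atom passes to the unique atom of its minimal model. If $X'=\mathbb P^4$, the second case must occur.

## 7. Proofs of the main theorems

Let $X$ be a cubic or Gushel–Mukai fourfold. The *small locus* $\tau\in H^2(X)$ is a single orbit of the Euler flow. On it, $U$ vanishes on the $22$-dimensional orthogonal complement of the ambient cohomology. On the ambient cohomology, $0$ is a double eigenvalue and the other eigenvalues are simple.

For Gushel–Mukai fourfolds this is proved in [BMP]. For cubics it follows from the presentation $\mathbb C[h]/(h^5-27qh^2)$ of the ambient quantum ring. That presentation also shows that the Jordan block at $0$ is nontrivial.

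Since $T(X)_{\mathbb Q}$ is irreducible, a tame $X$ has exactly one atom with nonzero transcendental part. Its rank is at most $24$, as one sees near the small locus.

### Proof of Theorems A and C

Here $T(X)$ has rank $21$. Suppose $X$ is rational. Then $X$ is tame by Theorem 5.2. Following its transcendental atom leads to a minimal surface $S$ with $p_g=1$ and transcendental rank $21$.

So $b_2(S)\ge22$, and the atom has rank exactly $24$. In particular, the small locus lies in $\mathcal D_X^\circ$.

The logarithm of the atom's monodromy in $z$ is proportional to multiplication by $c_1(S)$. This operator has rank $2$ unless $c_1(S)$ is numerically trivial. On the small locus, the atom is the sum of a trivial connection of rank $22$ and a connection of rank $2$. So the logarithm, being nilpotent, has rank at most $1$. Hence $S$ is a K3 surface of Picard rank one, and the atom is a K3 atom.

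The transcendental lattice of $K(X)$ is $T(X)$ up to sign [AT, Proposition 2.3], [P2, §3]. So $S$ has degree $d$ and is associated to $X$. For cubics, $d$ is therefore admissible [Ha]. For Gushel–Mukai fourfolds, $d\equiv2,4\pmod8$ and $d$ has no prime factor congruent to $3$ modulo $4$ [DIM, §6].

The lattice $N$ is the sum of a hyperbolic plane and $\langle d\rangle$. Since $T(S)$ has odd rank, its only Hodge isometries are $\pm1$. So Hodge isometries of $\Lambda$ induce exactly those isometries of $N$ that act by $\pm1$ on its discriminant group. By [Do, §7],
$$\mathfrak M(\Lambda)=X_0(n)^+,\qquad n=d/2,\tag{6}$$
the quotient of $X_0(n)$ by the Fricke involution.

By Proposition 6.3, the limit class of the atom of $X$ contains a cusp. On the other hand, $\wp$ is constant on the small locus, with value in the interior of $\mathfrak M(\Lambda)$. So the limit class also contains an interior point. Two distinct points of $X_0(n)^+$ are thus linked, and this curve has genus zero.

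By the classical list (see [Og]), this happens exactly when $n\le21$ or
$$n\in\{23,24,25,26,27,29,31,32,35,36,39,41,47,49,50,59,71\}.$$
For cubics, admissibility and $d>6$ leave $n=7,13,19,21,31,39,49$. For Gushel–Mukai fourfolds, the remaining values are $n=5,10,13,17,25,26,29,41,50$. ∎

### Arbitrary cubic fourfolds

**Lemma 7.1.** *Every smooth cubic fourfold $X$ is tame. Its transcendental atom is a K3 atom with lattice $\widetilde H(X)$, and its limit class contains $g(X)$.*

*Proof.* Identify the cohomology and $K$-theory of different cubics by deformation. The monodromy group is Zariski dense in $O=O(H^4_{\rm prim}(X,\mathbb C))$ [B1]. So $O$ preserves all Gromov–Witten invariants.

The Fermat cubic $X_1$ is rational, hence tame, and $A(X_1)$ has rank $21$ [B2]. A real element of $O$ therefore carries $\mathsf H(X)$ into $\mathsf H(X_1)$. So $X$ is convergent. Moreover, $\mathcal H_X$ is an orthogonal summand of a restriction of $\mathcal H_{X_1}$, and so it is good.

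Let $X_0$ be a very general member of $\mathcal C_{14}$. It is rational, so the preceding proof applies to it. Consider $\tau\in\mathsf H(X)$ near the small locus whose primitive component is zero or non-isotropic. Such points are dense, and each is $O$-conjugate to a point of $\mathsf H(X_0)$ near the small locus.

Hence the formal blocks of $X$ have ranks $24,1,1,1$ and are regular singular. The block of rank $24$ has poles of order at most one, with polar part of dimension at most one. That polar part is preserved by $O(T(X)_{\mathbb C})$, so it lies in $N_{\mathbb C}$. On the small locus, the decomposition of $K(X)$ agrees with that of $K(X_0)$. So $X$ is integral.

As for $X_0$, the lattice $\Lambda$ is even and unimodular of signature $(4,20)$. It contains the primitive cohomology lattice as a primitive sublattice. The complement consists of Hodge classes and is positive definite of rank $2$ and discriminant $3$. It is therefore $A_2$, and $\Lambda\cong\widetilde H(X)$.

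On the small locus, the connection on the primitive cohomology is trivial, so the polar part lies in $A_2\otimes\mathbb C$. If it vanished, self-duality would give $R=\Lambda_{\mathbb C}[[z]]$. Then $U$ would vanish on the block, contradicting the nontrivial Jordan block. So the polar part is an isotropic line in $A_2\otimes\mathbb C$. Thus (5) holds nearby, and $\wp=g(X)$ on the small locus. ∎

### Proof of Theorem D

Follow the transcendental atom of $X$ along a birational map to $\mathbb P^4$ or to $X'$. Suppose it reaches a minimal surface. That surface has symmetric Euler form, $p_g=1$ and $b_2=22$, so it is a K3 surface. By Proposition 6.3 and Lemma 7.1, $g(X)$ is then linked to a cusp, contrary to the hypothesis.

Hence $X$ is irrational, and the atom reaches $X'$. The same two results give the required Hodge isometry and show that $g(X)$ and $g(X')$ are linked. ∎

### Proof of Theorem B

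Since $d$ is admissible, $\widetilde H(X)$ is the Mukai lattice of a K3 surface of degree $d$ and Picard rank one [AT]. By (6), $\mathfrak M(\widetilde H(X))$ is a curve of positive genus. So linked points are equal.

Theorem D now gives a Hodge isometry $\widetilde H(X)\cong\widetilde H(X')$ that identifies the Gepner points. After composing with a Hodge isometry of $\widetilde H(X)$, it identifies the two lattices $A_2$. It therefore identifies the integral primitive Hodge structures. Voisin's Torelli theorem [V] gives $X\cong X'$. ∎
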